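\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\nnrm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1 \vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\rd}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[A logarithmic zeroth law]{A logarithmic zeroth law for generic finite-enstrophy data in the unforced 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeong and Yoneda constructed a sequence of initial velocities, bounded in $H^1(\T^3)$, for which the unforced Navier-Stokes equations dissipate at least $\nu^{1-a_0}$ for a small $a_0>0$, and asked whether $a_0=1$ is possible. We show that $a_0=1$ is reached up to a logarithm, by a fixed datum, and that this behavior is typical. For a residual set of data in $H^1(\T^3)$, every Leray-Hopf solution dissipates at least $|\log\nu|^{-C}$ along a sequence $\nu\to0$, in any given ball and within any given time. The same holds in $W^{1,p}$ for $2\le p<\infty$ and in the little H\"older spaces of every order less than one. No symmetry is imposed. The energy reaches the viscous scale through two generations of anti-parallel shear layers, the second perpendicular to the first.
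\end{abstract}

\maketitle

\section{Introduction}

According to the zeroth law of turbulence, the energy dissipated by a solution of
\begin{equation}\label{NS}
\rd_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0
\end{equation}
in a fixed time need not tend to zero with the viscosity $\nu$. The law describes a cascade only if the small scales are created by the flow, and a bound on the initial enstrophy is a natural way to require this. Under such a bound, the heat equation and the two-dimensional Navier-Stokes equations dissipate $O(\nu)$. Anything larger is due to vortex stretching.

Motivated by the hierarchy of anti-parallel vortices observed by Goto-Saito-Kawahara \cite{GSK}, Jeong-Yoneda \cite{JY1} found a sequence of data, bounded in $H^1$, with dissipation at least $\nu^{1-a_0}$ for a small $a_0>0$. They asked whether $a_0=1$ can be achieved. Further algebraic enhancement was obtained in \cite{JY2,JY3}. These flows are independent of $x_3$, so the vertical velocity is a passive scalar. In that class, the DiPerna-Lions theory \cite{DL} excludes $a_0=1$ for data which are bounded in $H^1$ and converge in $L^2$. With an external force of limited regularity, the actual zeroth law was proved by Bru\`e-De Lellis \cite{BD}; see also \cite{CP}, the passive scalar results \cite{DEIJ,AV}, and the survey \cite{Dr}.

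In this paper there is no force and no symmetry, and the datum does not depend on $\nu$. We prove that for a Baire-generic datum of finite enstrophy, the dissipation is at least a power of $1/|\log\nu|$ along a sequence of viscosities. In particular, every $a_0<1$ is attained. We do not remove the logarithm.

Let us describe the mechanism. It involves three flows.
\begin{itemize}
\item A smooth large-scale flow whose gradient at the origin has the single nonzero entry $\rd_2u_1=\beta>0$.
\item A localized stack of anti-parallel layers $S\lambda^{-1}\sin(\lambda x_1)e_2$, where $1\ll S\ll\lambda$ are powers of $|\log\nu|$.
\item A very weak wave $\varepsilon\sin(\Lambda x_3)e_1$, where $\Lambda$ is close to $\nu^{-1/2}$.
\end{itemize}
The large-scale flow slowly turns the layers. Let $a$ be the amplitude of the weak wave and $Y$ its component normal to the layers. Along the particle starting at the origin, to leading order,
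\begin{equation}\label{toy}
\dot a_2=-SY,\qquad \dot Y=-2\beta a_2 .
\end{equation}
This is the classical instability of a rotating shear flow \cite{Br}, written in the short-wave formalism of \cite{FV,LH}. Its rate is $\sigma=\sqrt{2\beta S}$, so the wave gains a factor $\nu^{-1/2}$ in a very short time. Amplification of each oscillatory layer by the preceding ones is also the basis of recent blow-up constructions for the Euler equations \cite{CM,Zh,ABC}.

Two difficulties arise in the fully nonlinear problem. First, the layers are Kelvin-Helmholtz unstable at a rate of order $S\gg\sigma$, and the weak wave eventually becomes unstable at a rate close to $\nu^{-1/2}$. We exclude both instabilities by an analytic norm which confines the Fourier transform near the lattice generated by $\lambda e_1$ and $\Lambda e_3$. Second, the mean flow generated by the weak wave shifts its phase by many wavelengths. This is the phenomenon studied by Cheverry \cite{Ch}, and we handle it by making the phase an unknown. We also use analytic energy estimates with a time-dependent radius, as in \cite{FT,KTVZ}, and the principle that a growing mode dominates its nonlinear corrections when the linear evolution grows more slowly than they do, as in \cite{Gr}.

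\section{The 3D Navier-Stokes equations and main theorems}

We work on $\T^3=(\mathbb R/2\pi\mathbb Z)^3$ and write $(\nabla u)_{ij}=\rd_ju_i$. Sup norms of matrices refer to the operator norm, and $\nrm{\cdot}$ is the $L^2$ norm. Throughout, $\X$ is the closure of the smooth divergence-free fields in one of the spaces
\[
W^{1,p}(\T^3)\quad(2\le p<\infty),\qquad C^{\vartheta}(\T^3)\quad(0<\vartheta<1).
\]
The main example is $\X=H^1$.

\begin{theorem}[Instantaneous cascade to the viscous scale]\label{thm1}
There is a constant $C_\X$, depending only on $\X$, with the following property. Let $u_0\in\X$, let $O\subset\T^3$ be a ball, and let $\delta>0$. For every sufficiently small $\nu>0$ there are $T_*\in(0,\delta)$ and a smooth solution $v$ of \eqref{NS} on $[0,T_*]$ such that
\[
\nrm{v(0)-u_0}_\X<\delta\qquad\text{and}\qquad
\nu\int_0^{T_*}\!\!\int_O|\nabla v|^2\,dxdt>|\log\nu|^{-C_\X}.
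\]
\end{theorem}

For a fixed datum $u_0$, put
\[
\epsilon_\nu(u_0;T,O)=\inf\ \nu\int_0^T\!\!\int_O|\nabla u|^2\,dxdt,
\]
where the infimum is over all Leray-Hopf solutions of \eqref{NS} with $u(0)=u_0$.

\begin{theorem}[Logarithmic zeroth law]\label{thm2}
There is a dense $G_\delta$ set $\mathcal R\subset\X$ such that for every $u_0\in\mathcal R$, every $T>0$ and every ball $O$,
\[
\limsup_{\nu\to0}\ |\log\nu|^{C_\X}\,\epsilon_\nu(u_0;T,O)\ge1 .
\]
In particular, $\limsup_{\nu\to0}\nu^{a_0-1}\epsilon_\nu(u_0;T,O)=\infty$ for every $a_0<1$.
\end{theorem}

\begin{remark}
The range of H\"older exponents is optimal up to the endpoint. If $u_0\in C^{1,\vartheta}$, the Euler solution is Lipschitz for a short time, and the relative energy inequality gives $\epsilon_\nu=O(\nu)$ on that time interval.
\end{remark}

\begin{remark}
By Drivas-Eyink \cite{DE}, a uniform bound in $L^3_tB^s_{3,\infty}$ with $s>1/3$ forces algebraic decay of the dissipation. Hence no such bound holds for $u_0\in\mathcal R$ on any interval $[0,T]$, even when $u_0$ is H\"older continuous with exponent close to one.
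\end{remark}

The passage from Theorem \ref{thm1} to Theorem \ref{thm2} is a standard category argument (cf. \cite{GG}).

\begin{proof}[Proof of Theorem \ref{thm2} from Theorem \ref{thm1}]
For a ball $O$ and $n\ge2$, let $\mathcal U_{n,O}$ be the interior in $\X$ of the set of $u_0$ such that $\epsilon_\nu(u_0;1/n,O)>|\log\nu|^{-C_\X}$ for some $\nu<1/n$. Let $v$ be given by Theorem \ref{thm1} with $\delta,\nu<1/n$. Every Leray-Hopf solution $u$ with the same viscosity satisfies the weak-strong stability estimate
\[
2\nu\int_0^{T_*}\nrm{\nabla(u-v)}^2dt\le\nrm{u(0)-v(0)}^2\exp\Big(2\int_0^{T_*}\nrm{\nabla v}_{L^\infty}dt\Big).
\]
Since $\X$ embeds in $L^2$, it follows that $v(0)\in\mathcal U_{n,O}$. Thus $\mathcal U_{n,O}$ is open and dense. We take $\mathcal R$ to be the intersection of these sets over $n$ and over a countable base of balls.
\end{proof}

The rest of the paper proves Theorem \ref{thm1}. We use the following convention. The parameter $S$ tends to infinity as $\nu\to0$. Several other parameters are powers of $S$, chosen one after another. An exponent $C$ depends only on $\X$ and on the exponents already chosen. Constants in $O(\cdot)$ and $o(\cdot)$, and the required size of $S$, may also depend on $u_0$, $O$ and $\delta$.

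\section{Short waves on an analytic Euler flow}\label{sec3}

In this section we show that a linear short wave of polynomially small amplitude is close to an exact solution, however large its gradient is.

\subsection{The norms}

We shall use the result in two cases. In each there are a wave direction $e$, a frequency $\kappa$, a loss parameter $P$ and a weight $m$ on $\mathbb Z^3$. Let $\lambda\ge S$ and $\Lambda\ge\lambda^2$ be integers.
\begin{align*}
&\text{Case I:}&&e=e_1,\quad\kappa=\lambda,\quad P=S,&&m(\xi)=m_{\rm I}(\xi)=\min_{n\in\mathbb Z}\big(|\xi-n\lambda e_1|+|n|\big),\\
&\text{Case II:}&&e=e_3,\quad\kappa=\Lambda,\quad P=\lambda,&&m(\xi)=\min_{n\in\mathbb Z}\big(m_{\rm I}(\xi-n\Lambda e_3)+|n|\big).
\end{align*}
In both cases $m$ is even and subadditive, $m(\kappa e)\le1$, and $\#\{m\le R\}=O(R^5)$ for $R\ge1$, uniformly in $\lambda,\Lambda$. If $\xi^\perp$ is the part of $\xi$ orthogonal to $e$, then
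\begin{equation}\label{mprop}
m(\xi)\le|\xi|\le\kappa m(\xi),\qquad|\xi^\perp|\le Pm(\xi),\qquad|\xi|\le Pm(\xi)\ \text{ if }|\xi|\le\kappa/2 .
\end{equation}

We call a function \emph{tame} if it has the form $c(t,y)$ in Case I, or $c(t,y,\lambda y_1)$ in Case II, where $c$ is continuous in $t$, periodic and holomorphic in the other variables on a strip of width $S^{-C}$, and bounded there by $S^C$. The exponent must not depend on $\lambda$ or $\Lambda$. A spatial derivative of a tame function is $P$ times a tame function. A tame function satisfies $\sum_\xi|\hat c(\xi)|\exp(S^{-C}m(\xi))\le S^C$.

Let $\rho$ be a negative power of $S$, let $T\le1$, and assume
\begin{equation}\label{nu}
0\le\sqrt\nu\le\rho/\kappa .
\end{equation}
Put $\m=1+\rho m$ and $\varpi=(\m+\nu|\xi|^2)^{1/2}$. Then $\sqrt\nu|\xi|\le\rho m$, so that $\m^{1/2}\le\varpi\le2\m$. We identify weights with Fourier multipliers. At time $t\in[0,T]$, set
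\[
\nrm f_s=\nrm{\m^se^{(2-t)\m}f},\qquad\mathcal M=\m^4e^{(2-t)\m},\qquad\nrm f_\pm=\nrm{\varpi^{\pm1}\mathcal Mf}.
\]
For $\gamma\ge0$, define
\begin{gather*}
\nnrm W_\gamma=\sup_{t\le T}e^{\gamma(T-t)}\nrm W_4+\Big\Vert e^{\gamma(T-t)}\big(\nrm W_++\nrm{\rd_tW}_-\big)\Big\Vert_{L^2(0,T)},\\
[f]_\gamma=\Big\Vert e^{\gamma(T-t)}\nrm f_-\Big\Vert_{L^2(0,T)} .
\end{gather*}
Each of the weights $\omega=\m^{1/2},\ \varpi^{\pm1},\ \varpi^{-1}\mathcal M$ satisfies $|\log\omega(\xi)-\log\omega(\eta)|\le10\rho\,m(\xi-\eta)$. Hence, for tame $c$ and small enough $\rho$,
\begin{equation}\label{comm}
\nrm{\omega c\,\omega^{-1}-c}_{L^2\to L^2}\le\sum_\xi|\hat c(\xi)|\big(e^{10\rho m(\xi)}-1\big)\le\rho S^C,
\end{equation}
with $C$ independent of $\rho$.

\subsection{The linearized equation}

Let $\bar u$ be a smooth Euler solution on $[0,T]$ with flow map $\Phi$, and put $F=\nabla\Phi$ and $g=F^TF$. We assume that $F$, $\dot F$ and $|F^{-T}e|^{-2}$ are tame. Since $\det F=1$, so are $F^{-1}$ and $G=\nabla\bar u\circ\Phi=\dot FF^{-1}$. If a perturbation is written as $w\circ\Phi=FW$, the linearized equation is
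\begin{equation}\label{lin}
\mathcal LW+\nabla q=f,\qquad\dv W=0,\qquad W(0)=0,
\end{equation}
where
\[
\mathcal LW=F^T\big(F\rd_tW+2\dot FW-\nu\Delta_\Phi(FW)\big),\qquad\Delta_\Phi=\dv(g^{-1}\nabla\,\cdot\,).
\]
We call $\gamma$ \emph{admissible} if the solutions of \eqref{lin} satisfy $\nnrm W_{2\gamma}\le S^C[f]_{2\gamma}$.

\begin{lemma}\label{lem:lin}
Let $\rho$ be a sufficiently small power of $S$. If $[f]_0<\infty$, then \eqref{lin} has a unique solution with $\nnrm W_0<\infty$. The fields $\tilde W=\mathcal MW$ and $\tilde w=F\tilde W$ satisfy
\begin{gather}
\nrm{\rd_tW}_-\le S^C\big(\nrm W_++\nrm f_-\big),\label{dt}\\
\mathcal L\tilde W+g\,\m\tilde W+\nabla\tilde q=\tilde f,\qquad\nrm{\varpi^{-1}\tilde f}\le S^C\big(\nrm f_-+\rho\nrm W_+\big),\label{conj}\\
\tfrac12\tfrac d{dt}\nrm{\tilde w}^2+S^{-C}\nrm W_+^2\le-\langle G\tilde w,\tilde w\rangle+S^C\nrm f_-^2,\label{energy}
\end{gather}
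with $C$ independent of $\rho$. In particular, every $\gamma\ge\nrm{\nabla\bar u}_{L^\infty}$ is admissible.
\end{lemma}

\begin{proof}
Since $\sqrt\nu P\le1$, we can write $\mathcal L=g\rd_t+\sum_{j\le2}c_j(\sqrt\nu\nabla)^j$ with tame $c_j$. We also have $g\ge S^{-C}$, and $\nrm{(\sqrt\nu\nabla)^jW}_-\le\nrm W_+$ for $j\le2$.

Apply $\varpi^{-1}\mathcal M$ to \eqref{lin} and pair with the divergence-free field $\varpi^{-1}\mathcal M\rd_tW$. By \eqref{comm}, this gives \eqref{dt}. Next, $\mathcal M\rd_tW=\rd_t\tilde W+\m\tilde W$. Using \eqref{comm} for both $\varpi^{-1}\mathcal M$ and $\varpi^{-1}$, we get $\nrm{\varpi^{-1}[\mathcal M,c]f}\le\rho S^C\nrm f_-$. Together with \eqref{dt}, this proves \eqref{conj}.

Pairing \eqref{conj} with $\tilde W$ yields
\[
\tfrac12\tfrac d{dt}\nrm{\tilde w}^2+\langle g\,\m\tilde W,\tilde W\rangle+\nu\sum_i\nrm{F^{-T}\nabla\tilde w_i}^2=-\langle G\tilde w,\tilde w\rangle+\langle\tilde f,\tilde W\rangle .
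\]
By \eqref{comm} for $\m^{1/2}$, the second term is at least $S^{-C}\nrm{\m^{1/2}\tilde W}^2$. The second and third terms together are therefore at least $S^{-C}\nrm W_+^2$, and \eqref{energy} follows for small $\rho$.

All test fields above are Fourier multipliers applied to $W$ or $\rd_tW$. So \eqref{dt} and \eqref{energy} also hold for the Fourier-Galerkin approximations, which gives existence. Uniqueness and the last assertion follow from Gr\"onwall's inequality.
\end{proof}

\subsection{The nonlinear wave}

From now on $\rho$ is fixed. Let $\ell=F^{-T}e$, and let $a(t,y)$ solve the amplitude equation
\begin{equation}\label{kelvin}
\dot a=-Ga+2\frac{\ell\cdot Ga}{|\ell|^2}\,\ell-\nu\kappa^2|\ell|^2a,\qquad a(0)\cdot e=0 .
\end{equation}
Since $\dot\ell=-G^T\ell$, we have $a\cdot\ell=0$ for all $t$. Thus $B=F^{-1}a$ is orthogonal to $e$, and the field
\begin{equation}\label{WL}
W^L=B\sin(\kappa e\cdot y)-\kappa^{-1}\big(\rd_eB-(\dv B)e\big)\cos(\kappa e\cdot y)
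\end{equation}
is divergence-free.

To a divergence-free field $W$ we attach coordinates which follow its mean motion in the direction $e$. Let $\Pi$ be the projection onto the frequencies $|\xi|\le\kappa/2$, and put
\begin{equation}\label{coord}
\zeta=\int_0^t\Pi(W\cdot e)\,dt',\qquad\Psi(t,y)=\Phi(t,y+\zeta e),\qquad H=\nabla\Psi,\qquad K=J^{-1}H,
\end{equation}
where $J=\det H=1+\rd_e\zeta$.

\begin{prop}\label{prop:wave}
Let $\gamma$ be admissible. There is an exponent $C_*$ such that the following holds. Suppose that
\begin{equation}\label{hyp}
\kappa^{-1}e^{\gamma T}\le\alpha\le P^{-C_*},\qquad\sum_{j\le3}\nrm{\nabla^jB(t)}_5\le\alpha e^{-\gamma(T-t)}\quad(0\le t\le T).
\end{equation}
Then \eqref{NS} has a smooth solution $\bar u+w$ on $[0,T]$ with $w(0)=W^L(0)$, of the form $w\circ\Psi=KW$, where
\[
\nnrm{W-W^L}_{2\gamma}\le P^C\alpha^2 .
\]
Moreover $\nrm{\zeta}_4+\nrm{\nabla\zeta}_4\le P^C\alpha$. The exponents $C_*$ and $C$ do not depend on $\kappa$ or $\alpha$.
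\end{prop}

\begin{proof}
\textit{Step I: the equation for $W$.}
By the Piola identity, $\dv W=0$ is equivalent to $\dv w=0$. Since $He=J\,F(t,y+\zeta e)e$, we have
\[
H^{-1}\big((\bar u+w)\circ\Psi-\rd_t\Psi\big)=J^{-1}b,\qquad b=W-\Pi(W\cdot e)e .
\]
Hence $\bar u+w$ solves \eqref{NS} if
\begin{equation}\label{full}
H^T\Big\{\rd_t(KW)+J^{-1}b\cdot\nabla(KW)+(\nabla\bar u\circ\Psi)KW-\nu\Delta_\Psi(KW)-\nu(\Delta\bar u)\circ\Psi\Big\}+\nabla q=0,
\end{equation}
where $\Delta_\Psi=J^{-1}\dv(JH^{-1}H^{-T}\nabla\,\cdot\,)$. Put $Z=(\zeta,\nabla\zeta,\sqrt\nu\nabla^2\zeta,\nu\nabla^3\zeta)$. After expanding the derivatives, \eqref{full} becomes $\mathcal LW+\nabla q=\mathcal N(W)$, where $\mathcal N(W)$ is a finite sum of terms of the following types:
\begin{enumerate}
\item[(i)] $(c(Z)-c(0))\rd_tW$, and $(c(Z)-c(0))(\sqrt\nu\nabla)^jW$ with $j\le2$;
\item[(ii)] $c(Z)$ times one of $\ \rd_t\zeta\,W,\quad\nabla\rd_t\zeta\,W,\quad P\,b\,W,\quad b\,\nabla^2\zeta\,W,\quad b\cdot\nabla W$;
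\item[(iii)] $\nu Pc(Z)$.
\end{enumerate}
Here each $c(Z)=c(t,y,Z)$ is holomorphic for $|Z|\le S^{-C}$ and is tame uniformly in such $Z$. In Case II this uses the fact that a shift along $e_3$ does not change $\lambda y_1$.

\medskip
\textit{Step II: products.}
Since $\sum_\xi\m^{-6}\le S^C$, we have
\begin{equation}\label{wiener}
\sum_\xi\m^se^{(2-t)\m}|\hat f(\xi)|\le S^C\nrm f_{s+3}.
\end{equation}
Subadditivity of $\m$ and Young's inequality then give
\begin{equation}\label{prod}
\nrm{f_1f_2}_4\le S^C\nrm{f_1}_4\nrm{f_2}_4,\qquad\nrm{f_1f_2}_-\le S^C\nrm{f_1}_4\nrm{f_2}_- .
\end{equation}
For the second bound, let $\eta,\xi$ be the frequencies of $f_1,f_2$. If $\m(\eta)\le\m(\xi)$, use $\varpi(\xi)\le2\m(\eta)\varpi(\xi+\eta)$ and apply \eqref{wiener} to $f_1$ with $s=1$. Otherwise apply \eqref{wiener} to $f_2$ with $s=0$, and use $\nrm{f_2}_3\le2\nrm{f_2}_-$.

The Taylor coefficients of $c$ of order $n$ in $Z$ have $\nrm\cdot_4$ norm at most $S^{C(1+n)}$. By \eqref{prod}, the map $Z\mapsto c(Z)$ is therefore bounded and Lipschitz for $\nrm\cdot_4$, with constants $S^C$, on a ball of radius $S^{-C}$.

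The essential point is that the transport term contains no factor $\kappa$. Indeed, $\hat b(\xi)\cdot e$ vanishes for $|\xi|\le\kappa/2$. For $|\xi|>\kappa/2$, incompressibility gives $|\hat b(\xi)\cdot e|\le2\kappa^{-1}|\xi^\perp||\hat W(\xi)|$. So by \eqref{mprop},
\[
|\hat b(\xi)\cdot\eta|\le P\,(1+2m(\xi))\,m(\eta)\,|\hat W(\xi)| .
\]
Using \eqref{wiener} with $s=1$, we obtain for any field $W'$
\begin{equation}\label{transport}
\nrm{b\cdot\nabla W'}_-\le\nrm{b\cdot\nabla W'}_{7/2}\le P^C\big(\nrm W_+\nrm{W'}_4+\nrm W_4\nrm{W'}_+\big).
\end{equation}

\medskip
\textit{Step III: the phase.}
On the range of $\Pi$ we have $|\xi|\le P^C\m$ and $\sqrt\nu|\xi|\le1$. Therefore
\[
e^{(2-t)\m}|\hat Z(t,\xi)|\le P^C\int_0^t\m\,e^{-(t-t')\m}\ e^{(2-t')\m}|\hat W(t',\xi)|\,dt' .
\]
The kernel $\m e^{-t\m}$ has $L^1$ norm at most $1$ and $L^2$ norm at most $\m^{1/2}$. Also $e^{\gamma(T-t)}$ decreases in $t$, and $\nrm W_{9/2}\le\nrm W_+$. Thus
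\begin{equation}\label{Z}
\sup_te^{\gamma(T-t)}\nrm Z_4+\Big\Vert e^{\gamma(T-t)}\nrm Z_{9/2}\Big\Vert_{L^2(0,T)}\le P^C\nnrm W_\gamma .
\end{equation}
In addition, $\nrm{\nabla\rd_t\zeta}_-\le P^C\nrm W_+$ and $\nrm{\nabla^2\zeta}_-\le P^C\nrm Z_{9/2}$.

Each term in (i) and (ii) has at least two factors controlled by $\nnrm W_\gamma$, and at most one factor needs the $L^2$ norm in time. For (iii), note that $\nu e^{2\gamma T}\le\alpha^2$ by \eqref{nu} and \eqref{hyp}. So if $\nnrm W_\gamma,\nnrm{W'}_\gamma\le r\le P^{-C}$, then \eqref{prod}--\eqref{Z} give
\begin{equation}\label{N}
[\mathcal N(W)]_{2\gamma}\le P^C(r^2+\alpha^2),\qquad[\mathcal N(W)-\mathcal N(W')]_{2\gamma}\le P^C(r+\alpha^2)\nnrm{W-W'}_\gamma .
\end{equation}

\medskip
\textit{Step IV: the fixed point.}
By \eqref{kelvin}, the leading term of $\mathcal LW^L$ is
\[
F^T\big(\dot a+Ga+\nu\kappa^2|\ell|^2a\big)\sin(\kappa e\cdot y)=\pi\,e\sin(\kappa e\cdot y),\qquad\pi=2\frac{\ell\cdot Ga}{|\ell|^2}.
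\]
It cancels with the leading term of $\nabla q^L$, where $q^L=\kappa^{-1}\pi\cos(\kappa e\cdot y)$. Recall that $\nu\kappa^2\le1$ and that $\rd_tB$ is a tame matrix times $B$. It follows that
\[
f^L:=\mathcal LW^L+\nabla q^L=\kappa^{-1}\big(R_1\sin(\kappa e\cdot y)+R_2\cos(\kappa e\cdot y)\big),
\]
where $R_1,R_2$ are linear combinations of $\nabla^jB$, $j\le3$, whose coefficients are $P^C$ times tame functions. Multiplication by $\exp(\pm i\kappa e\cdot y)$ is bounded in our norms because $m(\kappa e)\le1$. Hence \eqref{hyp} gives
\[
\nnrm{W^L}_\gamma\le P^C\alpha,\qquad[f^L]_{2\gamma}\le P^C\kappa^{-1}e^{\gamma T}\alpha\le P^C\alpha^2 .
\]

Consider the map which sends a divergence-free field $R$ to the solution of \eqref{lin} with $f=\mathcal N(W^L+R)-f^L$. By admissibility and \eqref{N}, it sends the ball $\nnrm R_{2\gamma}\le\alpha$ into the ball of radius $P^C\alpha^2$, with Lipschitz constant $P^C\alpha$. For large $C_*$ it has a fixed point, and we put $W=W^L+R$. By \eqref{Z} and \eqref{wiener}, $\nabla\zeta$ is uniformly small, so $\Psi$ is a diffeomorphism. Finally $\m\ge\rho|\xi|/\kappa$, so $W$ is continuous in time with values in every Sobolev space. Thus $\bar u+w$ is a smooth solution.
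\end{proof}

\section{Creation of the viscous scale by two generations of layers}

We may assume that $u_0$ is smooth and that $O$ is centered at the origin.

\subsection{The large-scale flow}

\begin{lemma}\label{lem:base}
There are $\beta>0$ and a divergence-free trigonometric polynomial $U_0$ such that
\[
\nrm{U_0-u_0}_\X<\delta/2,\qquad\nabla U_0(0)=\beta\,e_1\otimes e_2,\qquad\nrm{\nabla U_0}_{L^\infty}\le1.01\beta .
\]
\end{lemma}

\begin{proof}
Take $\beta>\nrm{\nabla u_0}_{L^\infty}$ and $L=\beta e_1\otimes e_2-\nabla u_0(0)$. Since $L$ is traceless, $Lx=\nabla\times(-\frac13x\times Lx)$. For small $d$, choose $0\le\chi_d\le1$ equal to $1$ for $|x|\le d^2$, supported in $|x|\le d$, and satisfying $|x|^j|\nabla^j\chi_d|=O(1/|\log d|)$ for $j=1,2$. Add $\nabla\times(-\frac13\chi_d\,x\times Lx)$ to $u_0$. This field is bounded in $C^1$ and supported in $|x|\le d$, so it tends to zero in $\X$ as $d\to0$. On its support, the new gradient is $(1-\chi_d)\nabla u_0(0)+\chi_d\beta e_1\otimes e_2+o(1)$.

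Now approximate the sum in $C^1$ by a divergence-free trigonometric polynomial. The resulting small error in the gradient at the origin can be removed with a fixed finite family of such polynomials.
\end{proof}

The Euler solution $U$ with datum $U_0$ is real analytic for a short time \cite{BB}, and so is its flow $\Phi_0$. They do not depend on $\nu$. Put
\[
F_0=\nabla\Phi_0,\qquad M=\nabla U\circ\Phi_0,\qquad k=F_0^{-T}e_1 .
\]
We choose the parameters
\[
N=\tfrac58|\log\nu|,\qquad S=N^{10},\qquad\sigma=\sqrt{2\beta S},\qquad T_1=N/\sigma=O(N^{-4}),\qquad h=S^{-p},
\]
with $p=2$ if $\X$ is a H\"older space. On $[0,T_1]$ we have $F_0=I+o(1)$ and $|M|\le(1.01+o(1))\beta$. The remaining powers of $S$ are chosen in the following order: $\rho$ for Case I, $\rho$ for Case II, the frequency $\lambda$ (rounded to an integer), and the amplitude $\alpha$ of the second wave.

\subsection{The first generation}

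Let $\chi(y)=\exp\big(h^{-2}\sum_i(\cos y_i-1)\big)$. This function is tame, $0<\chi\le\chi(0)=1$, and $\chi\le\exp(-|y|^2/5h^2)$ on $[-\pi,\pi]^3$. Let $A$ solve \eqref{kelvin} for the background $U$, with $e=e_1$, zero viscosity and $A(0)=S\chi e_2$. Put
\[
V=F_0^{-1}A,\qquad D=\int_0^tV\,dt' .
\]
Then $V_1=D_1=0$, and $V=S\chi\,\mathfrak v$ for a fixed analytic field $\mathfrak v$ with $\mathfrak v(0,y)=e_2$. By \eqref{kelvin} and Lemma \ref{lem:base}, $\rd_t\mathfrak v(0,0)$ is parallel to $e_1$. Hence $\mathfrak v_3=O(t^2+t|y|)$. Since $|y|\chi=O(h)$ and $h\le T_1$, on $[0,T_1]$ we obtain
\begin{equation}\label{small3}
A=S\chi\,(e_2+o(1)),\qquad V_3=O(N^2)=o(\sigma),\qquad D_3=O(N^{-2}).
\end{equation}

Write $\theta=\lambda y_1$. We write $f_1\simeq f_2$ if $\lambda(f_1-f_2)$ is tame in the sense of Case II.

\begin{lemma}\label{lem:first}
If $\lambda$ is a sufficiently large power of $S$, there is a smooth Euler solution $\bar u$ on $[0,T_1]$ with $\nrm{\bar u(0)-U_0}_\X=o(1)$, whose deformation matrix $F$ and Lagrangian velocity gradient $G=\dot FF^{-1}$ satisfy
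\begin{equation}\label{FG}
F\simeq F_0(I+\cos\theta\ D\otimes e_1),\qquad G\simeq M+\cos\theta\ A\otimes k .
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:wave} in Case I, with background $U$, zero viscosity, $T=T_1$ and $B=V/\lambda$. By Lemma \ref{lem:lin} we can take $\gamma=O(1)$, and then \eqref{hyp} holds with $\alpha=S^C/\lambda$. Let $\bar u$ be the resulting solution. Its datum is
\[
U_0+S\lambda^{-1}\chi\sin(\lambda x_1)e_2
\]
up to an error $S^C/\lambda$ in $C^1$. The second term has $W^{1,p}$ norm $O(Sh^{3/p})+o(1)$ and $C^\vartheta$ norm $O(S\lambda^{\vartheta-1})$. So it is $o(1)$ in $\X$.

A function $f$ with $\nrm f_4<\infty$ can be written as $c(y,\lambda y_1)$, where $c$ is holomorphic and bounded by $S^C\nrm f_4$ on a strip of width $S^{-C}$. To see this, assign to each frequency an integer $n$ attaining the minimum in $m_{\rm I}$, and use \eqref{wiener}. We understand the errors below in this holomorphic sense.

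We have $W=\lambda^{-1}V\sin\theta+O(S^C\lambda^{-2})$. As $V_1=0$, the functions $\zeta$ and $\rd_t\zeta$ are $O(S^C\lambda^{-2})$, and $\nabla\zeta=O(S^C\lambda^{-1})$. By Step I of the proof of Proposition \ref{prop:wave}, particles move in the coordinates \eqref{coord} with velocity $J^{-1}b$. Thus
\[
\dot y=\lambda^{-1}V(t,y)\sin\theta+O(S^C\lambda^{-2}),\qquad\dot\theta=\lambda\dot y_1=O(S^C\lambda^{-1}).
\]
This is a holomorphic system in $(y,\theta)$. On a strip of half the width its flow is holomorphic and moves points by at most $S^C/\lambda$. Therefore the flow of $\bar u$ is $\Phi(t,y)=\Phi_0(t,y+\phi)$, where $\phi(0)=0$ and
\[
\rd_t\phi=\lambda^{-1}V(t,y)\sin\theta+O(S^C\lambda^{-2}).
\]
Differentiating in $y$ gives $\nabla\phi\simeq\cos\theta\,D\otimes e_1$ and $\nabla\rd_t\phi\simeq\cos\theta\,V\otimes e_1$. Since $D_1=0$, the inverse of $I+\cos\theta\,D\otimes e_1$ is $I-\cos\theta\,D\otimes e_1$, and \eqref{FG} follows.
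\end{proof}

From now on we are in Case II, with this background $\bar u$ and the given viscosity $\nu$. We set
\[
\Lambda=\lfloor\rho\,\nu^{-1/2}\rfloor=e^{(0.8+o(1))N},
\]
so that \eqref{nu} holds. By \eqref{small3} and \eqref{FG},
\begin{equation}\label{covectors}
F^{-T}e_1\simeq k=e_1+o(1),\qquad\ell=F^{-T}e_3=e_3+o(1),\qquad Fe_3=e_3+o(1),\qquad F^{-1}A\simeq V .
\end{equation}
In particular the tameness assumptions of Section \ref{sec3} hold.

\subsection{Suppression of the Kelvin-Helmholtz instability}

Lemma \ref{lem:lin} only provides admissible rates of order $S$. We now reduce this to order $\sqrt S$.

\begin{lemma}\label{lem:KH}
If $\rho$ is a sufficiently small power of $S$, and then $\lambda$ is a sufficiently large power of $S$, the rate $\gamma=\frac34\sigma$ is admissible on $[0,T]$ for every $T\le T_1$.
\end{lemma}

\begin{proof}
In the notation of Lemma \ref{lem:lin}, put $E_0=\nrm{\tilde w}$ and $E_1=\nrm{\tilde W_1}$. In this proof the exponents $C$ are independent of $\rho$ and $\lambda$, and $\mathrm{Err}$ denotes any quantity bounded by
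\[
S^C\nrm f_-\big(\nrm f_-+\nrm W_+\big)+S^C\big(\rho+(\rho\lambda)^{-1/2}+\sqrt\nu\lambda\big)\nrm W_+^2 .
\]
Since $F^Tk\simeq e_1$, \eqref{energy} and \eqref{FG} give
\begin{equation}\label{E0}
\tfrac12\tfrac d{dt}E_0^2+S^{-C}\nrm W_+^2\le(1+o(1))S\,E_0E_1+O(1)E_0^2+\mathrm{Err}.
\end{equation}

To estimate $E_1$, multiply \eqref{conj} by $g^{-1}$:
\begin{equation}\label{Weq}
\rd_t\tilde W+\m\tilde W+2F^{-1}\dot F\tilde W-\nu F^{-1}\Delta_\Phi(F\tilde W)+g^{-1}\nabla\tilde q=g^{-1}\tilde f .
\end{equation}
Here $F^{-1}\dot F\simeq F^{-1}MF+\cos\theta\,V\otimes e_1$ and $V=V_2e_2+V_3e_3$. The viscous term is divergence-free, being the pull-back of the Laplacian of a divergence-free field. So $\tilde q=q_1+q_2$, where
\begin{align*}
\dv(g^{-1}\nabla q_1)&=-2\dv F^{-1}\big(M\tilde w+\cos\theta\,V_3\tilde W_1Fe_3\big),\\
\dv(g^{-1}\nabla q_2)&=-2\rd_2\big(\cos\theta\,V_2\tilde W_1\big)+\dv\big(g^{-1}\tilde f+\lambda^{-1}c\tilde W\big)
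\end{align*}
with $c$ tame. Pairing the first equation with $q_1$ and using \eqref{small3} and \eqref{covectors}, we get
\begin{equation}\label{q1}
\nrm{F^{-T}\nabla q_1}\le(2.02+o(1))\beta E_0+o(\sigma)E_1 .
\end{equation}

The large coefficient $V_2$ appears only in the equation for $q_2$, and we claim that
\begin{equation}\label{KH}
\big\Vert\varpi^{-1}|\nabla|^{-1}\rd_2\big(\cos\theta\,V_2\tilde W_1\big)\big\Vert\le S^C(\rho\lambda)^{-1/2}\nrm W_+ .
\end{equation}
Let $\eta$ be the frequency of $\tilde W$, let $j$ be that of $V_2$, and let $\xi=\eta+j\pm\lambda e_1$ be the output frequency. Since $V_2$ is tame in the sense of Case I, we have $\sum_j(1+|j|)|\hat V_2(j)|\le S^C$. There are three cases.
\begin{itemize}
\item If $|j|\ge\lambda/4$, the sum over $j$ gains a factor $\lambda^{-1}$.
\item If $|\xi|\ge\lambda/4$, then $|\xi_2|/|\xi|\le(4m(\xi)/\lambda)^{1/2}$, because $|\xi_2|\le m(\xi)$.
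\item Otherwise $\lambda/2\le|\eta|\le2\lambda$. In this range $|(\eta_2,\eta_3)|\le m(\eta)$. By incompressibility, the first component of the Fourier coefficient of $\tilde W$ at $\eta$ is at most $(2m(\eta)/\lambda)^{1/2}$ times its length.
\end{itemize}
Since $m^{1/2}\le\rho^{-1/2}\varpi$, Young's inequality proves \eqref{KH}.

Pair the equation for $q_2$ with $\varpi^{-2}q_2$. By \eqref{comm}, \eqref{conj} and \eqref{KH},
\[
\nrm{\varpi^{-1}\nabla q_2}\le S^C\Big(\nrm f_-+\big(\rho+(\rho\lambda)^{-1/2}\big)\nrm W_+\Big).
\]
Now pair the first component of \eqref{Weq} with $\tilde W_1$. The terms containing $q_2$ and $\tilde f$ belong to $\mathrm{Err}$. The terms $\m\tilde W_1$ and $-\nu\Delta_\Phi\tilde W_1$ have a favorable sign. The rest of the viscous term is bounded by $\nu S^C(\lambda|\nabla\tilde W|+\lambda^2|\tilde W|)$ and also belongs to $\mathrm{Err}$. Since $V_1=0$, the first component of $2F^{-1}\dot F\tilde W$ is $2k\cdot M\tilde w+O(S^C\lambda^{-1}|\tilde W|)$. Finally, $e_1\cdot g^{-1}\nabla q_1=F^{-T}e_1\cdot F^{-T}\nabla q_1$ is controlled by \eqref{covectors} and \eqref{q1}. Altogether,
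\begin{equation}\label{E1}
\tfrac12\tfrac d{dt}E_1^2\le(4.04+o(1))\beta E_0E_1+o(\sigma)E_1^2+\mathrm{Err}.
\end{equation}

Let $\mathcal E=E_0^2+\frac S{4\beta}E_1^2$. Then $SE_0E_1\le\sqrt{\beta S}\,\mathcal E=\sigma\mathcal E/\sqrt2$, and $2.01/\sqrt2<3/2$. Combine \eqref{E0} and \eqref{E1}, and choose first $\rho$ and then $\lambda$ so that the part of $\mathrm{Err}$ which is quadratic in $W$ is absorbed. This is possible because $\sqrt\nu$ is smaller than every power of $S$. We arrive at
\[
\tfrac12\tfrac d{dt}\mathcal E+S^{-C}\nrm W_+^2\le\tfrac32\sigma\,\mathcal E+S^C\nrm f_-^2 .
\]
Multiplying by $e^{3\sigma(T-t)}$, integrating and using \eqref{dt} proves the lemma.
\end{proof}

\subsection{The second generation}

Let $a$ solve \eqref{kelvin} for the background $\bar u$, with $e=e_3$, $\kappa=\Lambda$ and $a(0)=e_1$. Put
\[
B^0=F^{-1}a,\qquad\mathcal G(t)=1+\nrm{B^0(t)}.
\]

\begin{lemma}\label{lem:growth}
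There is $T_*\in[T_1/2,T_1]$ such that $\mathcal G(T_*)\ge e^{0.9N}$ and
\[
\sum_{j\le3}\nrm{\nabla^jB^0(t)}_5\le S^C\,\mathcal G(T_*)\,e^{-\frac34\sigma(T_*-t)}\qquad(0\le t\le T_*).
\]
\end{lemma}

\begin{proof}
Let $Y=k\cdot a$. By \eqref{FG}, $Ga=Ma+\cos\theta\,AY+O(S^C\lambda^{-1}|a|)$. We also have $\dot k=-M^Tk$, $k\cdot A=0$, $k\cdot\ell=o(1)$ and $\ell\cdot A\simeq V_3=o(\sigma)$. So \eqref{kelvin} gives the precise form of \eqref{toy}:
\[
\dot a=-\cos\theta\,AY+O(1)|a|+o(\sigma)|Y|,\qquad\dot Y=-2k\cdot Ma+o(1)|a|+o(\sigma)|Y| .
\]
Put $z=(S/2\beta)^{1/2}Y$, and let a prime denote $\sigma^{-1}\rd_t$. Then $(a,z)$ solves a linear system with tame coefficients which differ by $o(1)$ from those of
\begin{equation}\label{limit}
a'=-\chi\cos\theta\ z\,e_2,\qquad z'=-\beta^{-1}e_1\cdot Ma .
\end{equation}
For real $(y,\theta)$, the symmetric part of \eqref{limit} has norm at most $1.005+o(1)$. By tameness the same bound holds for the exact system on a complex strip of width $S^{-C}$. On that strip,
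\begin{equation}\label{upper}
|B^0|\le S^Ce^{1.02\sigma t}.
\end{equation}
These exponents do not depend on $\rho$ or $\lambda$.

At $y=0$, $\theta=0$, the coefficients differ by $o(1)$ from those of $a_2'=-z$, $z'=-a_2$, $a_1'=a_3'=0$. This constant system has eigenvalues $1,-1,0,0$, and its expanding coordinate is $z-a_2$. The cone $|(z+a_2,a_1,a_3)|\le2(z-a_2)$ contains the initial vector and is invariant under the exact system. In this cone $(z-a_2)'\ge0.99(z-a_2)$. Hence
\begin{equation}\label{lower}
|B^0(T_1,0)|\ge S^{-C}e^{0.99N}.
\end{equation}

Next we compare norms. By \eqref{upper}, $\sum_\xi|\hat B^0(\xi)|\exp(S^{-C_0}m_{\rm I}(\xi))\le e^{2N}$ for some $C_0$ independent of $\rho$, and we may assume $\rho\le S^{-C_0-1}$. Recall that $m\le m_{\rm I}$ and $|\xi|\le\lambda m_{\rm I}$. Since $S\gg N$, the frequencies with $m_{\rm I}>1/\rho$ contribute at most $1$ to $\nrm{\nabla^jB^0}_5$ for $j\le3$. On the remaining frequencies, $\m\le2$ and $|\xi|\le\lambda/\rho$. Therefore
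\begin{equation}\label{compare}
\sum_{j\le3}\nrm{\nabla^jB^0(t)}_5\le S^C\mathcal G(t).
\end{equation}
By \eqref{wiener}, \eqref{lower} and \eqref{compare}, $\mathcal G(T_1)\ge S^{-C}e^{0.99N}$.

Let $T_*$ maximize $\mathcal G(t)e^{-\frac34\sigma t}$ on $[0,T_1]$. The maximum is at least $S^{-C}e^{0.24N}$, and by \eqref{upper} it is at most $S^Ce^{0.27\sigma T_*}$. Since $S^C=e^{o(N)}$, we get $\sigma T_*\ge(\frac89-o(1))N$ and
\[
\log\mathcal G(T_*)\ge\big(0.24+\tfrac23-o(1)\big)N\ge0.9N .
\]
The asserted bound on $B^0$ follows from \eqref{compare} and the choice of $T_*$.
\end{proof}

\subsection{Completion of the proof}

Now $P=\lambda$ is a fixed power of $S$. Let $\alpha$ be a negative power of $S$, to be chosen below. Put $B=\varepsilon B^0$ with $\varepsilon=S^{-C}\alpha/\mathcal G(T_*)$, where $C$ is the exponent in Lemma \ref{lem:growth}. We take $T=T_*$ and $\gamma=\frac34\sigma$, which is admissible by Lemma \ref{lem:KH}. Since
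\[
\Lambda^{-1}e^{\gamma T_*}\le e^{(-0.05+o(1))N}\le\alpha,
\]
the hypotheses \eqref{hyp} hold. Proposition \ref{prop:wave} gives a smooth solution $v=\bar u+w$ of \eqref{NS} on $[0,T_*]$ with
\[
v(0)=\bar u(0)+\varepsilon\sin(\Lambda x_3)e_1 .
\]
We have $\varepsilon\Lambda\le e^{(-0.1+o(1))N}$, so the last term tends to zero in $C^1$. By Lemmas \ref{lem:base} and \ref{lem:first}, $\nrm{v(0)-u_0}_\X<\delta$ for small $\nu$. Also $T_*\le T_1\to0$.

It remains to estimate the dissipation. Let $O'$ be the ball concentric with $O$ of half the radius. Outside $O'$ the function $S\chi$ is negligible, so $G=O(1)$ and $|B^0|\le S^C$ there. Since $\mathcal G(T_*)\ge e^{0.9N}$, almost all of the $L^2$ norm of $B^0(T_*)$ lies in $O'$. Moreover $|\rd_tB|\le S^C|B|$ pointwise. Hence
\begin{equation}\label{mass}
\nrm{B(t)}_{L^2(O')}\ge S^{-C}\alpha\qquad\text{for }T_*-S^{-C}\le t\le T_* .
\end{equation}
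By \eqref{mprop} and \eqref{wiener}, $\nrm{\nabla(W-W^L)}_{L^\infty}\le\Lambda S^C\alpha^2$. The same inequalities show that $\nrm B_{C^2}\le S^C\alpha$ and that $K$, $K^{-1}$ and $\nabla K$ are bounded by $S^C$. As $\Lambda\alpha\ge1$, it follows that
\[
\rd_3(w\circ\Psi)=\Lambda\,KB\cos(\Lambda y_3)+O(\Lambda S^C\alpha^2).
\]
One integration by parts in $y_3$ gives
\[
\int_{O'}|B|^2\cos^2(\Lambda y_3)\,dy\ge\frac12\int_{O'}|B|^2dy-S^C\alpha^2\Lambda^{-1}.
\]
The map $\Psi$ moves points by $o(1)$, so $\Psi(O')\subset O$. It also satisfies $|H|\le S^C$ and $\frac12\le J\le2$. For the times in \eqref{mass} we conclude that
\[
\nrm{\nabla v(t)}_{L^2(O)}\ge\Lambda\big(S^{-C}\alpha-S^C\alpha^2\big)-O(S),
\]
with $C$ independent of $\alpha$. We fix $\alpha$ to be so small a power of $S$ that the right-hand side is at least $\Lambda\alpha^2$. Since $\nu\Lambda^2\ge\rho^2/4$,
\[
\nu\int_0^{T_*}\!\!\int_O|\nabla v|^2\,dxdt\ge\tfrac14\rho^2\alpha^4S^{-C}.
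\]
All exponents depend only on $\X$, and $S=(\frac58|\log\nu|)^{10}$. This proves Theorem \ref{thm1}. \qed

\section{Conclusion}

Near any datum of finite enstrophy, we placed a stack of anti-parallel layers and a perpendicular wave at nearly the viscous scale. We followed the exact Navier-Stokes solution until this wave reached an amplitude which is only logarithmically small. As a consequence, the zeroth law holds up to a logarithm for generic data, without forcing or symmetry.

The result has three limitations. The lower bound for a fixed datum holds along a sequence of viscosities. Genericity is in the sense of Baire category, not of probability. Finally, the logarithm remains, with a large exponent that we have not optimized. It is inherent in our argument, because the wave draws its energy from layers whose own energy is logarithmically small. Reaching $a_0=1$ with finite enstrophy seems to require an unbounded number of generations, each passing almost all of its energy to the next.

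\end{document}
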